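\documentclass[11pt]{amsart}
\usepackage[a4paper,text={150mm,232mm},centering]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\blam}{\boldsymbol{\lambda}}
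\DeclareMathOperator{\lm}{lm}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[Toric degenerations of moduli spaces of vector bundles]{Toric degenerations and disk potential functions for moduli spaces of vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space of stable bundles on a curve, of any rank and with fixed determinant of coprime degree, degenerates to a toric Fano variety. The degeneration yields a monotone Lagrangian torus whose disk potential function is a Laurent polynomial mirror with prescribed Newton polytope. The main step shows that the fusion coefficients of $\mathfrak{sl}_r$ count lattice points in the slices of a single rational polyhedral cone. It combines a zigzag ordering of the affine Dynkin diagram with the Cartier operator.
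\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For coprime integers $r \geq 2$ and $d$ and a genus $g \geq 2$, consider the space of flat connections
$$
\cM(r,d) = \Big\{ (A_i,B_i)_{i=1}^g \in \mathrm{SU}(r)^{2g} \colon \prod_{i=1}^g [A_i,B_i] = e^{2\pi \sqrt{-1}\, d/r} \Big\} \Big/ \mathrm{SU}(r).
$$
Once a smooth projective curve $C$ of genus $g$ is chosen, the Narasimhan--Seshadri theorem identifies it with the moduli space $\cM_C(r,d)$ of stable bundles of rank $r$ with a fixed determinant of degree $d$. This is a Fano manifold of dimension $(r^2-1)(g-1)$. It is a multiplicative relative of a polygon space: holonomies take the place of the sides, and a decomposition into pairs of pants takes the place of a triangulation.

This paper settles the existence of toric degenerations, and with it the existence of Laurent polynomial mirrors, for these manifolds in every rank. We say that $X$ \emph{degenerates} to $Y$ if both are fibers of a flat projective family over a smooth connected curve. All toric varieties in this paper are normal and irreducible.

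In rank two the subject is well developed. Jeffrey--Weitsman \cite{JW} constructed a densely defined torus action from each pants decomposition. Sturmfels--Xu \cite{SX} in genus zero and Manon \cite{Man} in general produced the corresponding toric degenerations. Belmans--Galkin--Mukhopadhyay \cite{BGM} used them to obtain monotone Lagrangian tori and the mirrors known as graph potentials. In arbitrary rank, Manon \cite{Man} reduced the degeneration problem to the algebra of conformal blocks on a pair of pants, and he solved it in rank three \cite{Man3}. To our knowledge, no toric degeneration, monotone torus, or Laurent polynomial mirror was known for $r \geq 4$.

The main theorem is the following.

\begin{thmx}\label{thmA}
Let $r \geq 2$ and $d$ be coprime, let $C$ be a smooth projective curve of genus $g \geq 2$, and let $\Gamma$ be a connected trivalent graph of genus $g$ with one leaf. Then $\cM_C(r,d)$ degenerates to a toric Fano variety $Y_\Gamma$, which does not depend on $C$.

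Moreover, every non-empty moduli space of semistable parabolic $\mathrm{SL}_r$-bundles on a smooth stable pointed curve degenerates to a toric variety.
\end{thmx}

Let $P_\Gamma$ be the convex hull of the primitive ray generators of the fan of $Y_\Gamma$. We equip $\cM_C(r,d)$ with a K\"ahler form in the class $c_1$.

\begin{thmx}\label{thmB}
The manifold $\cM_C(r,d)$ contains a monotone Lagrangian torus whose disk potential function $W_\Gamma$ has Newton polytope $P_\Gamma$, with coefficient $\pm 1$ at every vertex. For each $j \geq 2$, the constant term of $W_\Gamma^{\,j}$ is the descendant Gromov--Witten invariant $j!\,\langle \psi^{j-2}\,\mathrm{pt} \rangle$ of $\cM_C(r,d)$ in anticanonical degree $j$.
\end{thmx}

The second sentence follows from the first by a theorem of Tonkonog \cite{Ton}. It says that $W_\Gamma$ is a mirror in the sense of quantum periods.

What has been missing in higher rank is a polytope for the pair of pants. Tensor product multiplicities of $\mathfrak{sl}_r$ count lattice points in the slices of one cone \cite{BZ,KT}. For their level $k$ analogues, the fusion coefficients $\dim \cV_k(\lambda,\mu,\nu)$, polytope formulas were known for $r \leq 4$, see Rasmussen--Walton \cite{RW}. For general $r$ there is a rule by puzzles \cite{BKPT}. Fran\c{c}ois--Tarrago \cite{FT} deduced from it a formula for the asymptotics as a sum of volumes of several polytopes. A toric degeneration requires a single convex cone which is compatible with the multiplication of conformal blocks, and we construct one.

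\begin{thmx}\label{thmC}
For every $r \geq 2$, there are a rational polyhedral cone $\cK_r$ in $\Lambda_\R$, where $\Lambda = \Z^{r(r+3)/2-1}$, and a linear map $\pi$ on $\Lambda$ such that
$$
\dim \cV_k(\lambda,\mu,\nu) = \# \{ y \in \cK_r \cap \Lambda \colon \pi(y) = (\lambda,\mu,\nu,k) \}
$$
for all $k$ and all weights $\lambda,\mu,\nu$ of level $k$. Moreover, the algebra $\bigoplus \cV_k(\lambda,\mu,\nu)$ has a filtration whose associated graded algebra is $\C[\cK_r \cap \Lambda]$.
\end{thmx}

Our approach resembles the method of Kim--Lau--Zheng \cite{KLZ} for polygon spaces. Following Hausmann--Knutson and Nohara--Ueda, they view a polygon space as a torus reduction of a Grassmannian, so that the Gelfand--Zeitlin degeneration descends to it. They then use the central fiber to restrict the classes of holomorphic disks and to count the basic ones. We follow this second step in Section~\ref{sec_disk}. As for the degeneration, a conformal block on a pair of pants is a weight vector in the coordinate ring of a flag variety, subject to one condition for each node of the affine Dynkin diagram. We degenerate it by taking its leading term in a Gelfand--Zeitlin type monomial order.

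The difficulty is that these $r$ conditions admit no common adapted basis in general, already for $r=3$. So one cannot obtain the cone by adding inequalities to a known parametrization of a canonical basis. We get around this in two stages. First, we place the affine Dynkin diagram in zigzag position, so that each of its roots has height $\pm 1$ or $\pm 2$. Two explicit products of minors then show that a distinguished lattice point lies in the interior of the cone of leading exponents. Second, we show with the Cartier operator that this alone forces the leading exponents to be all the lattice points of a rational polyhedral cone. The compatibility of the Cartier operator with leading terms is an idea of Knutson \cite{Knu}, and polyhedrality comes from Thurston's theorem on integral norms \cite{Thu}.

Two things are left open. The cone $\cK_r$ is defined by an explicit monomial order, but we list its facets only for $r \leq 3$ (Appendix~\ref{app}). We also do not compute the coefficients of $W_\Gamma$ at lattice points of $P_\Gamma$ other than the vertices.

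\section{Moduli spaces and conformal blocks}\label{sec_blocks}

This section collects the facts on conformal blocks that we need, and rewrites the blocks on a pair of pants as spaces of polynomials.

\subsection{Algebras of conformal blocks}

Let $G = \mathrm{SL}_r(\C)$. We record a dominant weight by its Dynkin labels $\lambda = (\lambda_1,\dots,\lambda_{r-1})$. We write $V_\lambda$ for the irreducible representation, $\lambda^*$ for the highest weight of its dual, and $|\lambda| = \sum_s \lambda_s$. The weight has \emph{level $k$} if $|\lambda| \leq k$, and we then put $\lambda_0 \coloneqq k - |\lambda|$.

For a stable pointed curve $C$ and weights $\blam$ of level $k$ at its marked points, let $\cV_k(C;\blam)$ be the space of conformal blocks \cite{TUY}. For $\PP^1$ with the marked points $0,1,\infty$, we write $\cV_k(\lambda,\mu,\nu)$. This is a space of $G$-invariant linear forms on $V_\lambda \otimes V_\mu \otimes V_\nu$. Two such blocks are multiplied by restricting their tensor product along the Cartan embeddings $V_{\lambda+\lambda'} \subset V_\lambda \otimes V_{\lambda'}$ at the three points. Levels add under this product.

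Fix $\blam$ and $k \geq 1$, and set
$$
R(C) \coloneqq \bigoplus_{j \geq 0} \cV_{jk}(C; j\blam).
$$
If $C$ is smooth, this algebra is finitely generated and $\Proj R(C)$ is the moduli space of semistable parabolic bundles with weights $\blam/k$, see \cite{Pau,Tel}. For one marked point, $k=r$, and $\blam = r\varpi_{r-d}$ with $0<d<r$ coprime to $r$, it is the section ring of the ample generator $\Theta$ of the Picard group of $\cM_C(r,d)$ \cite[\S 9]{BL}. The anticanonical bundle is $\Theta^{\otimes 2}$ \cite{Ram}.

Let $\Gamma$ be a connected trivalent graph with the same genus as $C$ and one leaf for each marked point. Let $C_\Gamma$ be the stable curve with dual graph $\Gamma$, and fix an order of the three half-edges at each vertex. A \emph{labeling of degree $j$} assigns a weight of level $jk$ to every half-edge, so that the two halves of an internal edge carry dual weights and the leaves carry $j\blam$. Define
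$$
R_\Gamma \coloneqq \bigoplus_{j \geq 0} \ \bigoplus_{\text{labelings of degree } j} \ \bigotimes_{v} \cV_{jk}(\lambda_v,\mu_v,\nu_v),
$$
where $\lambda_v,\mu_v,\nu_v$ are the weights around the vertex $v$. The multiplication is taken vertex by vertex.

\begin{theorem}[Manon \cite{Man}]\label{thm_manon}
\begin{enumerate}
\item The algebras $R(C)$ are the fibers of a sheaf of graded commutative algebras on the stack of stable pointed curves, whose graded pieces are vector bundles.
\item The graded algebra $R(C_\Gamma)$ has a multiplicative $\Z$-filtration whose associated graded algebra is $R_\Gamma$.
\end{enumerate}
\end{theorem}

\subsection{The zigzag position}

Let $\varepsilon_1,\dots,\varepsilon_r$ be the standard characters of the diagonal torus $T \subset G$. List the odd numbers in $\{1,\dots,r\}$ in increasing order, followed by the even numbers in decreasing order:
$$
(b_1,\dots,b_r) = (1,3,5,\dots,6,4,2).
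$$
Reading the indices modulo $r$, put $\gamma_s \coloneqq \varepsilon_{b_s} - \varepsilon_{b_{s+1}}$. Then $\gamma_1,\dots,\gamma_{r-1}$ are the simple roots of a Borel subgroup $B_\gamma$, and $-\gamma_0$ is its highest root. The $r$ pairs $\{b_s,b_{s+1}\}$ are
\begin{equation}\label{eq_pairs}
\{1,2\}, \quad \{r-1,r\}, \quad \text{and} \quad \{i-2,i\} \ \text{ for } 3 \leq i \leq r.
\end{equation}
Let $e_s$ and $f_s$ be root vectors for $\gamma_s$ and $-\gamma_s$. Let $v^+ \in V_\lambda$ and $v^- \in V_\nu$ be the highest and the lowest weight vector for $B_\gamma$, normalized compatibly with the Cartan embeddings.

\begin{proposition}[Feingold--Fredenhagen \cite{FF}]\label{prop_FF}
Let $\lambda,\mu,\nu$ have level $k$. The map $\phi \mapsto \phi(v^+ \otimes \,\cdot\, \otimes v^-)$ is an isomorphism from $\cV_k(\lambda,\mu,\nu)$ onto
\begin{equation}\label{eq_walton}
\big\{ \xi \in V_\mu^* \text{ of weight } \lambda - \nu^* \colon f_s^{\lambda_s+1} \xi = 0 \text{ for all } s \in \Z/r \big\},
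\end{equation}
where $\lambda$ and $\nu^*$ are regarded as dominant weights for $B_\gamma$. These maps are compatible with products.
\end{proposition}

\begin{proof}
The map is injective because $v^+ \otimes v^-$ generates $V_\lambda \otimes V_\nu$. For $s \neq 0$, the condition in \eqref{eq_walton} follows from $f_s^{\lambda_s+1}v^+ = 0$ and $f_s v^- = 0$. For $s=0$, the operator $(f_0 \otimes z^{-1})^{\lambda_0+1}$ kills the highest weight vector of the integrable module at $0$, while $z^{-1}$ vanishes at $\infty$ and equals $1$ at $1$. The main theorem of \cite{FF}, conjectured by Walton, says that \eqref{eq_walton} has dimension $\dim \cV_k(\lambda,\mu,\nu)$. (Their form of the statement is obtained by the Chevalley involution and \eqref{eq_sl2} below.) Compatibility with products follows from the normalization of $v^\pm$.
\end{proof}

\subsection{Conformal blocks as polynomials}

Let $U \subset G$ be the group of lower unitriangular matrices $x = (x_{ij})$. Its coordinate ring $\C[x]$ is the polynomial ring in the $N \coloneqq r(r-1)/2$ variables $x_{ij}$ with $i>j$. For $0 \neq f \in \C[x]$, define the \emph{right degrees} and \emph{left degrees}
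$$
\deg^a f \coloneqq \deg_t f\big(x(1+tE_{a+1,a})\big) \quad (1 \leq a < r), \qquad
\deg_{ij} f \coloneqq \deg_t f\big((1+tE_{ij})x\big) \quad (i>j).
$$
For $s \in \Z/r$, let $\deg_s \coloneqq \deg_{ij}$, where $\{i,j\} = \{b_s,b_{s+1}\}$. We collect $2r-1$ of these degrees in the vector
$$
\delta(f) \coloneqq \big( (\deg^a f)_{1 \leq a < r},\, (\deg_s f)_{s \in \Z/r} \big).
$$
Note that $\delta(ff') = \delta(f) + \delta(f')$. Inequalities between vectors are meant componentwise.

Let $v_\mu \in V_\mu$ be the highest weight vector for the \emph{upper triangular} Borel subgroup. The map $\xi \mapsto \xi(x v_\mu)$ identifies $V_\mu^*$ with
$$
\{ f \in \C[x] \colon \deg^a f \leq \mu_a \text{ for all } a \},
$$
where $0$ is understood to satisfy every degree bound. This is dual to the standard presentation of $V_\mu$ by the relations $E_{a+1,a}^{\mu_a+1}v_\mu = 0$. Under this identification, the Cartan product becomes the product of polynomials, and $\deg_{ij}$ of the polynomial attached to $\xi$ is the largest $e$ with $E_{ij}^e\xi \neq 0$. The $T$-weight of $\xi$ is read off from any monomial $x^m$ of its polynomial as
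\begin{equation}\label{eq_weight}
w(m,\mu) \coloneqq \sum_{i>j} m_{ij}(\varepsilon_j - \varepsilon_i) - \sum_a \mu_a(\varepsilon_1 + \dots + \varepsilon_a).
\end{equation}

The representation theory of $\mathfrak{sl}_2$ gives, for $\xi \neq 0$ of weight $w$,
\begin{equation}\label{eq_sl2}
\max\{ e \colon f_s^e \xi \neq 0 \} = \max\{ e \colon e_s^e \xi \neq 0 \} + \langle w, \gamma_s^\vee \rangle.
\end{equation}
The matrix $f_s$ is lower triangular if $b_s < b_{s+1}$, and $e_s$ is lower triangular otherwise. This suggests the following definition. Put
$$
\Lambda \coloneqq \Z^N \times \Z^{r-1} \times \Z^r.
$$
For $y = (m,\mu,n) \in \Lambda$ and $w = w(m,\mu)$, set
$$
\lambda_s \coloneqq \begin{cases} n_s & \text{if } b_s < b_{s+1}, \\ n_s + \langle w,\gamma_s^\vee \rangle & \text{if } b_s > b_{s+1}, \end{cases}
\qquad \nu^*_s \coloneqq \lambda_s - \langle w,\gamma_s^\vee \rangle, \qquad k \coloneqq \sum_{s \in \Z/r} \lambda_s,
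$$
and define the linear map $\pi(y) \coloneqq (\lambda,\mu,\nu,k)$. The value $\pi(y)$ determines $\mu$, $w$ and $n$, and conversely. Proposition~\ref{prop_FF} and \eqref{eq_sl2} now give the following.

\begin{lemma}\label{lem_poly}
Let $\lambda,\mu,\nu$ have level $k$, and let $w$ and $n$ be determined by them as above. Then $\cV_k(\lambda,\mu,\nu)$ is identified with the space of polynomials $f$ such that $\delta(f) \leq (\mu,n)$ and every monomial $x^m$ of $f$ satisfies $w(m,\mu) = w$. The product of blocks corresponds to the product of polynomials.
\end{lemma}

\section{The cone of leading monomials}\label{sec_cone}

In this section we define the cone, and we show that a distinguished lattice point lies in its interior. This is the only place where the zigzag position is used.

\subsection{The monomial order}

Give $x_{ij}$ the degree $i-j$. Order monomials first by this degree, and then lexicographically with
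$$
x_{21} > x_{31} > \dots > x_{r1} > x_{32} > \dots > x_{r2} > \dots > x_{r,r-1}.
$$
Every monomial has only finitely many predecessors. Let $\lm(f)$ denote the leading monomial of $f$.

\begin{definition}
Let
$$
S \coloneqq \{ (m,\mu,n) \in \Lambda \colon \lm(f) = x^m \text{ and } \delta(f) \leq (\mu,n) \text{ for some } f \neq 0 \},
$$
and let $\cK \subset \Lambda_\R$ be the closed convex cone spanned by $S$. The \emph{center} is
$$
c \coloneqq (\one, 2 \cdot \one, 2 \cdot \one) \in \Lambda,
$$
where $\one$ stands for a vector with all entries equal to $1$.
\end{definition}

The set $S$ is a semigroup contained in the non-negative orthant. It generates $\Lambda$ as a group, as one sees by taking $f=1$ and $f = x_{ij}$. The degree bounds are linear conditions with integer coefficients, so $f$ can always be chosen in $\Z[x]$.

\begin{lemma}\label{lem_minor}
Consider the minor of $x$ with rows $i_1 < \dots < i_a$ and columns $j_1 < \dots < j_a$. If $i_u > j_u$ for all $u$, then its leading monomial is $x_{i_1j_1} \cdots x_{i_aj_a}$.
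\end{lemma}

\begin{proof}
The minor is homogeneous, so only the lexicographic order matters. The largest variable in the submatrix is $x_{i_1j_1}$, and its cofactor is a minor of the same kind. The claim follows by induction on $a$.
\end{proof}

\subsection{Two products of minors}

For $e \in \{1,2\}$, partition the positions $\{(i,j) \colon r \geq i > j \geq 1\}$ into maximal chains of the form
$$
(i,j),\ (i+e,j+1),\ (i+2e,j+2),\ \dots.
$$
A chain starting at $(i,j)$ meets exactly the rows $i,i+e,i+2e,\dots$ that are at most $r$. For $e=1$, the chains start at the positions $(i,1)$. For $e=2$, they start at the positions $(i,1)$ and $(i,i-1)$. To each chain we attach the minor of $x$ on its rows and columns. Let $\sigma_e$ be the product of these minors over all chains.

\begin{lemma}\label{lem_sigma}
The polynomials $\sigma_1$ and $\sigma_2$ have the following properties.
\begin{enumerate}
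\item $\lm(\sigma_1) = \lm(\sigma_2) = x^{\one}$.
\item $\deg^a \sigma_1 \leq 1$ for all $a$, and $\deg_{ij} \sigma_1 \leq i-j$ for all $i>j$.
\item $\deg_{i,i-2} \sigma_2 \leq 1$ for $3 \leq i \leq r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma~\ref{lem_minor}, since the chains partition the variables.

Left multiplication by $1+tE_{ij}$ adds $t$ times row $j$ to row $i$. A minor therefore has $\deg_{ij} \leq 1$, and it has $\deg_{ij} = 0$ unless it uses row $i$ and omits row $j$. Similarly, a minor has $\deg^a \leq 1$, and it has $\deg^a = 0$ unless it uses column $a$ and omits column $a+1$.

The factors of $\sigma_1$ have rows $\{l,\dots,r\}$ and columns $\{1,\dots,r-l+1\}$ for $2 \leq l \leq r$. Exactly one of them has last column $a$. Those using row $i$ and omitting row $j$ are given by $j < l \leq i$. This proves (2).

A factor of $\sigma_2$ uses row $i$ and omits row $i-2$ only if its chain starts in row $i$, that is, at $(i,1)$ or at $(i,i-1)$. In the second case all of its columns have index at least $i-1$. Row $i-2$ of $x$ vanishes in these columns, so the row operation does not change this factor. Only the chain starting at $(i,1)$ remains, which proves (3).
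\end{proof}

\begin{proposition}\label{prop_interior}
The center $c$ lies in the interior of $\cK$.
\end{proposition}

\begin{proof}
For an integer $q \geq 1$, let $h \coloneqq \sigma_1^{q-1}\sigma_2$, so that $\lm(h) = x^{q\one}$. By Lemma~\ref{lem_sigma},
$$
\deg_{i,i-2} h \leq 2(q-1)+1 = 2q-1.
$$
By \eqref{eq_pairs}, the remaining components of $\delta$ are the right degrees, $\deg_{21}$, and $\deg_{r,r-1}$. On $h$, each of them is at most $(q-1)+A$, where $A$ is the largest component of $\delta(\sigma_2)$. We fix $q \geq A$, so that
$$
\delta(h) \leq (2q-1)\one.
$$

Let $y = (m,\mu,n) \in \Lambda$ be arbitrary, and choose $q_0 \geq 0$ with $m + q_0\one \geq 0$. For $u \geq 1$, the polynomial $f = x^{m+q_0\one}h^u$ has leading exponent $m + (q_0+uq)\one$. For large $u$,
$$
\delta(f) \leq \delta(x^{m+q_0\one}) + u(2q-1)\one \leq (\mu,n) + 2(q_0+uq)\one.
$$
Hence $y + (q_0+uq)c \in S$, and so $c + \epsilon y \in \cK$ for some $\epsilon > 0$. Applying this to a basis of $\Lambda$ and its negative, we conclude by convexity.
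\end{proof}

\begin{remark}
If the affine Dynkin diagram is put in the usual position, one of the left degrees is $\deg_{r1}$. Since $\deg_{r1}\sigma_1 = r-1$, the argument above then breaks down as soon as $r \geq 4$.
\end{remark}

\section{Classification of leading monomials}\label{sec_class}

The goal of this section is to show that $S$ is the set of all lattice points of a rational polyhedral cone, and to deduce Theorem~\ref{thmC}.

\subsection{The Cartier operator}

For a prime $p$, let $\Tr \colon \F_p[x] \to \F_p[x]$ be the linear map given by
\begin{equation}\label{eq_trace}
\Tr\big(x^{pm+(p-1)\one}\big) = x^m \quad (m \geq 0),
\end{equation}
and by zero on all other monomials. The map $h\,dx \mapsto \Tr(h)\,dx$ on forms of top degree is the Cartier operator, which does not depend on coordinates \cite[\S 1.3]{BK}. Thus \eqref{eq_trace} also holds in any other polynomial coordinate system with Jacobian $1$. The degrees in $\delta$ are defined over $\F_p$ by the same formulas as over $\C$.

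\begin{lemma}\label{lem_trace}
Let $(m,\mu,n) \in \Lambda$ with $m \geq 0$. Suppose that $h \in \F_p[x]$ satisfies
$$
\lm(h) = x^{pm+(p-1)\one} \quad \text{and} \quad \delta(h) \leq p(\mu,n) + 2(p-1)\one.
$$
Then $\lm(\Tr h) = x^m$ and $\delta(\Tr h) \leq (\mu,n)$.
\end{lemma}

\begin{proof}
The map $m \mapsto pm+(p-1)\one$ preserves the monomial order, which gives the first claim.

For the second, consider a left degree $\deg_{ij}$. Each $x \in U$ can be written uniquely as $(1+tE_{ij})x'$ with $x'_{ij} = 0$. Explicitly, $x_{ij} = t$ and $x_{il} = x'_{il} + tx'_{jl}$ for $l<j$, and the other entries of $x$ and $x'$ agree. So $(t,x')$ is a polynomial coordinate system with Jacobian $1$, in which $\deg_{ij}$ is the degree in $t$. The same holds for a right degree $\deg^a$, with $x = x'(1+tE_{a+1,a})$ and $x'_{a+1,a}=0$.

Let $n'$ be the component of $(\mu,n)$ that belongs to the chosen degree. If $t^e$ occurs in $\Tr h$, then $t^{pe+p-1}$ occurs in $h$ by \eqref{eq_trace}. Hence $pe+p-1 \leq pn'+2p-2$. This gives $e < n'+1$, that is, $e \leq n'$.
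\end{proof}

\begin{proposition}\label{prop_key}
If $y \in \Lambda$ and $y + c \in \Int \cK$, then $y \in S$.
\end{proposition}

\begin{proof}
Write $y = (m,\mu,n)$. The interior of $\cK$ lies in the open orthant, so $m \geq 0$. Choose $y_1,\dots,y_l \in S$ which generate the group $\Lambda$ and span a cone $\cK'$ having $y+c$ in its interior. The semigroup $S'$ generated by the $y_i$ contains all lattice points of some translate of $\cK'$ \cite{Kho}. Therefore, for all large primes $p$,
$$
p(y+c) - c = py + (p-1)c \in S'.
$$

Choose $h_i \in \Z[x]$ witnessing $y_i \in S$, and take $p$ so large that it divides none of their leading coefficients. A suitable product of the $h_i$, reduced modulo $p$, satisfies the hypotheses of Lemma~\ref{lem_trace}. Consequently, for all large $p$, there is $f \in \F_p[x]$ with $\lm(f) = x^m$ and $\delta(f) \leq (\mu,n)$.

Now write $f = x^m + \sum a_{m'}x^{m'}$, where $x^{m'}$ runs over the finitely many monomials smaller than $x^m$. The condition $\delta(f) \leq (\mu,n)$ is a finite system of inhomogeneous linear equations in the $a_{m'}$. Its coefficients are integers that do not depend on $p$. We have shown that the system is solvable modulo all large primes. The ranks of its matrix and its augmented matrix are unchanged modulo large primes, so it is solvable over $\Q$. Hence $y \in S$.
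\end{proof}

\subsection{Polyhedrality}

The next lemma is a form of Thurston's theorem \cite{Thu}. We reproduce the short argument of de la Salle \cite{Sal}, which does not need symmetry.

\begin{lemma}\label{lem_thurston}
Let $\varphi \colon \Lambda_\R \to \R$ be concave and positively homogeneous, with $\varphi(\Lambda) \subset \Z$. Then $\varphi$ is the minimum of finitely many integral linear forms.
\end{lemma}

\begin{proof}
The set $Q$ of linear forms $\ell \geq \varphi$ is compact and convex, and $\varphi = \min_{\ell \in Q} \ell$. Let $\ell_0$ be an exposed point of $Q$, so that $\ell_0$ is the only minimizer of $\ell(y_0)$ for some $y_0 \in \Lambda_\R$. Choose $y_j \in \Lambda$ with $y_j/j \to y_0$, and fix $y \in \Lambda$. Let $\ell_j,\ell'_j \in Q$ attain the minimum at $y_j$ and at $y_j+y$, respectively. By compactness and uniqueness, both sequences converge to $\ell_0$. Since
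$$
\ell_j'(y) \leq \varphi(y_j+y) - \varphi(y_j) \leq \ell_j(y),
$$
the number $\ell_0(y)$ is a limit of integers. So every exposed point of $Q$ is integral, and there are only finitely many of them. By Straszewicz's theorem, $Q$ is their convex hull.
\end{proof}

\begin{theorem}\label{thm_cone}
There is a finite set $\mathcal{L}$ of integral linear forms on $\Lambda$, each taking the value $1$ at $c$, such that
$$
S = \{ y \in \Lambda \colon \ell(y) \geq 0 \text{ for all } \ell \in \mathcal{L} \}.
$$
In particular, $\cK$ is a rational polyhedral cone and $S = \cK \cap \Lambda$.
\end{theorem}

\begin{proof}
Define $\varphi(y) \coloneqq \max\{ t \in \R \colon y - tc \in \cK \}$. This is finite, because $c \in \Int \cK$ by Proposition~\ref{prop_interior} and $\cK$ lies in the non-negative orthant. The function $\varphi$ is concave and positively homogeneous, and
$$
\varphi(y+tc) = \varphi(y)+t, \qquad \cK = \{\varphi \geq 0\}, \qquad \Int \cK = \{\varphi > 0\}.
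$$
Proposition~\ref{prop_key} says that every $y \in \Lambda$ with $\varphi(y) > -1$ belongs to $S$. In particular, $S = \cK \cap \Lambda$.

For any $y \in \Lambda$, put $j = \lceil \varphi(y) \rceil$. Then $\varphi(y-jc) > -1$, so $y-jc \in S$ and $\varphi(y) \geq j$. Thus $\varphi(y)$ is an integer, and Lemma~\ref{lem_thurston} provides $\mathcal{L}$. Each $\ell \in \mathcal{L}$ satisfies $\ell(\pm c) \geq \varphi(\pm c) = \pm 1$, so $\ell(c) = 1$.
\end{proof}

We are now in a position to prove the polyhedral fusion rule.

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $\cK_r$ be the intersection of $\cK$ with the half-space $|\mu| \leq k$, where $\mu$ and $k$ are the components of $\pi$. It is a rational polyhedral cone by Theorem~\ref{thm_cone}. The rank of $\Lambda$ is $N+2r-1 = r(r+3)/2-1$.

Let $y = (m,\mu,n) \in \cK_r \cap \Lambda$. Then $y \in S$, witnessed by some $f$. The torus $T$ normalizes the one-parameter subgroups that define $\delta$. So the weight component of $f$ containing $x^m$ is again a witness. By \eqref{eq_sl2}, all the numbers $\lambda_s$ and $\nu_s^*$ with $s \in \Z/r$ are non-negative, so $\lambda$ and $\nu$ have level $k$. By Lemma~\ref{lem_poly}, $x^m$ is the leading monomial of a block in $\cV_k(\lambda,\mu,\nu)$. Conversely, the leading monomial of such a block gives a point of $\cK_r \cap \Lambda$ over $(\lambda,\mu,\nu,k)$.

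The dimension of a space of polynomials equals the number of its leading monomials. This proves the formula for $\dim \cV_k(\lambda,\mu,\nu)$. Finally, filter each $\cV_k(\lambda,\mu,\nu)$ by leading monomials. Since leading terms multiply, the associated graded algebra is $\C[\cK_r \cap \Lambda]$.
\end{proof}

\section{Toric degenerations of moduli spaces}\label{sec_degen}

In this section we glue copies of $\cK_r$ along a trivalent graph. We keep the notation $\blam$, $k$, $\Gamma$ of Section~\ref{sec_blocks}, and assume that $\Proj R(C)$ is non-empty.

Let $S_\Gamma$ be the set of tuples $(j,(y_v)_v)$, with $j \geq 0$ and $y_v \in \cK_r \cap \Lambda$, such that each $\pi(y_v)$ has level $jk$ and the weights in the $\pi(y_v)$ form a labeling of degree $j$. These conditions are linear. So $S_\Gamma$ is the set of lattice points of a rational polyhedral cone, and it has finitely many elements in each degree $j$. Therefore
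$$
Y_\Gamma \coloneqq \Proj \C[S_\Gamma]
$$
is a normal projective toric variety. Applying Theorem~\ref{thmC} at every vertex, we obtain a filtration of $R_\Gamma$ with
\begin{equation}\label{eq_grGamma}
\gr R_\Gamma \simeq \C[S_\Gamma].
\end{equation}
It is indexed by a lexicographically ordered lattice.

We use the following standard fact on Gr\"obner degenerations, see for instance \cite{And}. Let $R$ be a graded algebra with finite dimensional pieces and a multiplicative filtration indexed by a lexicographically ordered lattice, finite on each piece. If $\gr R$ is generated in degree one, then so is $R$. In that case $\Proj \gr R \subset \PP^q$ lies in the closure of the $\mathrm{PGL}_{q+1}$-orbit of $\Proj R \subset \PP^q$ in the Hilbert scheme.

\begin{proposition}\label{prop_family}
Let $C$ be a smooth stable pointed curve. For every sufficiently divisible $e$, there is a flat family $\cX \subset \PP^q \times B$ over a smooth connected curve $B$ having $\Proj R(C)$ and $Y_\Gamma$ among its fibers. These two fibers are embedded by the degree $e$ parts of $R(C)$ and of $\C[S_\Gamma]$.
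\end{proposition}

\begin{proof}
Choose $e$ so that the $e$-th Veronese subalgebras of $\C[S_\Gamma]$ and $R(C)$ are generated in degree one. Replace all the algebras by their $e$-th Veronese subalgebras. By \eqref{eq_grGamma} and Theorem~\ref{thm_manon}(2), the algebras $R_\Gamma$ and $R(C_\Gamma)$ are then generated in degree one as well.

The stack of stable pointed curves is irreducible. So there is a family of stable pointed curves over a smooth connected affine curve $B'$ with fibers $C_\Gamma$ and $C$ at two points $t_0$ and $t_1$. Pull back the sheaf of algebras of Theorem~\ref{thm_manon}(1) to $B'$. Shrinking $B'$ around $\{t_0,t_1\}$, we may assume that its degree one part is free, say of rank $q+1$. The subalgebra generated by this part is torsion free, hence flat over $B'$. By Nakayama's lemma, it agrees with the whole algebra after localizing at $t_0$ or at $t_1$. Its $\Proj$ is thus a flat family in $\PP^q$ with fibers $\Proj R(C_\Gamma)$ and $\Proj R(C)$.

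Consider the resulting map from $\mathrm{PGL}_{q+1} \times B'$ to the Hilbert scheme of $\PP^q$, and let $Z$ be the closure of its image. Then $Z$ is irreducible, closed, and invariant under $\mathrm{PGL}_{q+1}$. It contains $\Proj R(C)$ and $\Proj R(C_\Gamma)$. By the fact recalled above, it also contains $\Proj R_\Gamma$, and then $Y_\Gamma$. Any two points of an irreducible variety lie on an irreducible curve. We take $B$ to be the normalization of such a curve through $\Proj R(C)$ and $Y_\Gamma$.
\end{proof}

\begin{lemma}\label{lem_fano}
Let $\cX \subset \PP^q \times B$ be a flat family over a smooth connected curve. Suppose that a fiber $X$ is a Fano manifold with $\cO(1)|_X \simeq K_X^{-a}$, and that the fiber $Y$ over another point $0 \in B$ is a toric variety. Then, over a neighborhood of $0$, the fibers other than $Y$ are smooth, and
$$
\cO(1) \simeq K_{\cX/B}^{-a}
$$
on the smooth locus of $\cX \to B$. In particular, $Y$ is a toric Fano variety.
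\end{lemma}

\begin{proof}
Smoothness is an open condition. The line bundle $\cO(1) \otimes K_{\cX/B}^{a}$ is trivial on $X$, and $H^1(X,\cO_X) = 0$. So it has a nowhere vanishing section over a non-empty Zariski open subset of $B$. Over a neighborhood of $0$, regard this as a rational section on the smooth locus of $\cX \to B$. Its divisor is a multiple of $Y_{\mathrm{reg}}$, since $Y$ is reduced and irreducible. Multiplying by a power of a local coordinate at $0$, we obtain a trivialization. As $Y$ is normal, it follows that $-aK_Y$ is a very ample Cartier divisor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The statement on parabolic bundles is Proposition~\ref{prop_family}. For $\cM_C(r,d)$, we may assume $0<d<r$. Take one marked point, $k=r$, and $\blam = r\varpi_{r-d}$, and choose $e$ even. Then $\cO(1)$ restricts to $\Theta^{\otimes e}$, which is the $(e/2)$-th power of the anticanonical bundle. So $Y_\Gamma$ is Fano by Lemma~\ref{lem_fano}.
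\end{proof}

\section{Disk potential functions}\label{sec_disk}

This section passes from the degeneration to holomorphic disks and proves Theorem~\ref{thmB}.

Let $L$ be a monotone Lagrangian torus in a closed symplectic manifold $X$, with its standard spin structure. For a class $\beta \in \pi_2(X,L)$ of Maslov index two, let $n_\beta$ be the degree of the evaluation map on the space of $J$-holomorphic disks in $\beta$ with one boundary marked point, for generic $J$. The \emph{disk potential function} is
$$
W_L \coloneqq \sum_\beta n_\beta\, z^{\partial\beta} \in \Z[H_1(L;\Z)].
$$
A class of Maslov index two has minimal positive area. So if $\partial\beta \neq 0$, no bubbling occurs in the class $\beta$ for any compatible $J$. For such a class, the space of $J$-holomorphic disks is therefore non-empty whenever $n_\beta \neq 0$, and it computes $n_\beta$ whenever it is regular.

The next proposition is due in substance to Galkin--Mikhalkin \cite{GM}. It goes back to Nishinou--Nohara--Ueda \cite{NNU}, and it corresponds to the treatment of the basic classes in \cite{KLZ}. We include a proof that makes no assumption on the singularities of the toric variety.

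\begin{proposition}\label{prop_newton}
In the situation of Lemma~\ref{lem_fano}, suppose that $Y \subset \PP^q$ is embedded by a complete linear system. Let $P$ be the convex hull of the primitive ray generators of the fan of $Y$. Then $X$, with any K\"ahler form in the class $c_1(X)$, contains a monotone Lagrangian torus $L$ such that $W_L$ has Newton polytope $P$, with coefficient $\pm 1$ at each vertex.
\end{proposition}

\begin{proof}
Let $M$ be the character lattice of $Y$, let $n = \dim Y$, and let
$$
\Delta = \{ m \in M_\R \colon \langle v,m \rangle \geq -1 \text{ for all } v \in P \}.
$$
By Lemma~\ref{lem_fano}, we can choose homogeneous coordinates $z_m$ on $\PP^q$, indexed by $m \in a\Delta \cap M$, so that $z_m/z_0$ restricts to the character $\chi^m$ on $Y$. Let $\omega$ be the Fubini--Study form in these coordinates, scaled so that a line has area $1/a$. Let $t$ be a local coordinate on $B$ at $0$, and write $X_t$ for the fibers. For small $t \neq 0$, the form $\omega|_{X_t}$ represents $c_1$. By Moser's argument, $(X_t,\omega)$ is symplectomorphic to $X$. We proceed in three steps.

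\smallskip\noindent
\textbf{Step 1: the torus.} Away from $H \coloneqq \{z_0 = 0\}$, we have $\omega = d\eta$ with
$$
\eta = \frac{1}{4\pi a}\, d^c \log \sum_m |z_m/z_0|^2.
$$
On the dense torus of $Y$, the function $\log \sum |\chi^m|^2$ is invariant under the compact torus. It is convex and proper in logarithmic coordinates, because $0 \in \Int\Delta$. So it attains its minimum along an orbit $L_0$ of the compact torus, and $\eta|_{L_0} = 0$. We identify $H_1(L_0;\Z)$ with the dual lattice of $M$.

Let $V \subset Y_{\mathrm{reg}}$ be a relatively compact open set containing $L_0$. For small real $t$, symplectic parallel transport gives symplectic embeddings $\phi_t \colon V \to X_t$ with $\phi_0 = \mathrm{id}$. Put $L_t \coloneqq \phi_t(L_0)$. The trace of $L_0$ under the transport is isotropic for $\omega$, so $\eta|_{L_t}$ is exact. By Stokes' theorem, a disk $u$ in $X_t$ with boundary on $L_t$ has area $(u \cdot H)/a$.

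By Lemma~\ref{lem_fano}, $z_0$ is a section of $K_{\cX/B}^{-a}$. On $Y$ it is a constant multiple of the $a$-th power of the invariant $n$-vector field, so its phase along $L_0$ is constant. Its phase along $L_t$ is therefore null-homotopic, and the Maslov index of $u$ is $2(u \cdot H)/a$. Thus $L_t$ is monotone, and the disks of Maslov index two are those with $u \cdot H = a$.

\smallskip\noindent
\textbf{Step 2: the Newton polytope lies in $P$.} Let $u$ be a disk of Maslov index two which is holomorphic for the complex structure of $X_t$. The function $z_m/z_0$ has no zeros on $L_t$, and there it is homotopic to $\chi^m$. By the argument principle,
\begin{equation}\label{eq_argument}
\langle \partial u, m \rangle = u \cdot \{z_m = 0\} - a \geq -a \qquad (m \in a\Delta \cap M).
\end{equation}
Since $a\Delta$ is a lattice polytope, this means that $\partial u \in P$. As $0 \in P$, every exponent of $W_{L_t}$ lies in $P$.

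\smallskip\noindent
\textbf{Step 3: the vertices.} Let $v$ be a vertex of $P$, and let $A_v$ be the set of lattice points of the facet $\{\langle v,m \rangle = -a\}$ of $a\Delta$. Suppose that $u$ is as in Step 2 and $\partial u = v$. By \eqref{eq_argument}, the disk $u$ misses $\{z_m = 0\}$ for every $m \in A_v$. Let $\kappa$ bound all the ratios $|z_{m'}/z_m|$ on a fixed neighborhood of $L_0$ in $\PP^q$. By the maximum principle, $u$ lies in the compact set
$$
Z_v \coloneqq \{ |z_{m'}| \leq \kappa |z_m| \text{ for all } m \in A_v \text{ and all } m' \} \subset \PP^q.
$$
The coordinates $z_m$ with $m \in A_v$ do not vanish on $Z_v$. Hence $Z_v \cap Y$ lies in the affine chart $Y_v \simeq \C \times (\C^*)^{n-1}$ of the ray through $v$, which is smooth.

Enlarge $V$ so that it contains $Z_v \cap Y$ for every vertex $v$. For small $t$, the set $Z_v \cap X_t$ lies in the image under $\phi_t$ of a fixed compact subset of $V \cap Y_v$. So the disks under consideration become disks in this compact set with boundary on $L_0$. They are holomorphic for complex structures that converge smoothly to that of $Y_v$ as $t \to 0$.

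There are no holomorphic spheres in $Y_v$. Every non-constant holomorphic disk in $(Y_v,L_0)$ is a Blaschke product in the first factor, and its boundary class is a positive multiple of $v$. The disks of degree one are regular, and their evaluation map is a diffeomorphism onto $L_0$ \cite{CO}. By Gromov compactness, our disks converge to these as $t \to 0$. By the implicit function theorem, for small $t$, the holomorphic disks in $X_t$ of Maslov index two with boundary class $v$ form a regular family whose evaluation map is a diffeomorphism onto $L_t$. So the coefficient of $z^v$ in $W_{L_t}$ is $\pm 1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Apply Proposition~\ref{prop_newton} to the family constructed in the proof of Theorem~\ref{thmA}. The embedding of $Y_\Gamma$ is given by a complete linear system, because $S_\Gamma$ consists of all lattice points of a cone. This gives the first assertion.

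By \cite{Ton}, for any monotone Lagrangian torus $L$ in a closed monotone symplectic manifold and any $j \geq 2$, the constant term of $W_L^{\,j}$ equals $j!\,\langle \psi^{j-2}\,\mathrm{pt} \rangle$, summed over the classes with $c_1 = j$. This gives the second assertion.
\end{proof}

\appendix
\section{The cone in ranks two and three}\label{app}

We write out the cone in the two cases that were known before \cite{SX,Man3}.

For $r=2$, there is one variable and all three components of $\delta$ are the usual degree. The cone is
$$
0 \leq m \leq \min(\mu, n_0, n_1),
$$
which is the quantum Clebsch--Gordan rule.

For $r=3$, order the components of $\delta$ as $(\deg^1,\deg^2;\deg_{21},\deg_{32},\deg_{31})$, and write $n_{21},n_{32},n_{31}$ for the corresponding bounds. Put $\Delta_{23} \coloneqq x_{21}x_{32} - x_{31}$. Then
\begin{align*}
\delta(x_{21}) &= (1,0;1,0,0), & \delta(x_{32}) &= (0,1;0,1,0), \\
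\delta(x_{31}) &= (1,0;0,1,1), & \delta(\Delta_{23}) &= (0,1;1,0,1).
\end{align*}
These four polynomials, together with the constant $1$ placed in each of the five unit degrees, are the nine blocks of level one. By \cite{Man3}, they generate the three-point algebra subject to one cubic relation. Their leading terms also satisfy exactly one relation, again cubic. Comparing Hilbert series, we see that the leading terms generate $\cK_3 \cap \Lambda$.

The product $x_{21}^{m_{21}-u}\,x_{32}^{m_{32}-u}\,x_{31}^{m_{31}}\,\Delta_{23}^{u}$ has leading monomial $x^m$ for every integer $u$ with $0 \leq u \leq \min(m_{21},m_{32})$. Imposing $\delta \leq (\mu,n)$ and eliminating $u$, we find that $\cK_3$ is given by
\begin{gather*}
m_{31} \geq 0, \qquad m_{21} \leq n_{21}, \qquad m_{32} \leq \mu_2, \\
\max(0,\ m_{31}+m_{32}-n_{32},\ m_{21}+m_{31}-\mu_1) \leq \min(m_{21},\ m_{32},\ n_{31}-m_{31}).
\end{gather*}
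Each of these twelve linear inequalities has slack exactly $1$ at the center, in agreement with Theorem~\ref{thm_cone}. Two of them involve the bound $n_{31}$ together with another degree bound. So the cone is not obtained by imposing the degree bounds one at a time.

\end{document}
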